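\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbf{H}}
\newcommand{\SO}{\mathbf{SO}}
\newcommand{\PO}{\mathbf{PO}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\dist}{dist}

\title[Gluings without totally geodesic submanifolds]{Hyperbolic gluings without totally geodesic submanifolds and their trace fields}
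\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We cut arithmetic hyperbolic manifolds along hypersurfaces that are not totally geodesic, and reassemble the parts. In every dimension $n\geq4$ this gives closed hyperbolic $n$-manifolds with no closed immersed totally geodesic submanifold of dimension between $2$ and $n-1$. We also realize every totally real multiquadratic extension of a totally real field $k\neq\Q$ as the adjoint trace field of a closed hyperbolic $n$-manifold without totally geodesic hypersurfaces. None of these manifolds is commensurable to a gluing of pieces with totally geodesic boundary.
\end{abstract}
\maketitle

\section{Introduction}

The known constructions of nonarithmetic hyperbolic manifolds that work in all dimensions go back to Gromov and Piatetski-Shapiro \cite{GPS}. In their examples, as in those of Raimbault \cite{Raimbault}, Gelander--Levit \cite{GL} and Agol--Belolipetsky--Thomson \cite{Agol,BT}, pieces of arithmetic manifolds are glued along totally geodesic hypersurfaces.

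Such gluings can be studied through two commensurability invariants of Vinberg \cite{Vinberg}, the \emph{(adjoint) trace field} and the \emph{ambient group}. By Emery and Mila \cite{EM}, a gluing of arithmetic pieces defined over $k$ has as trace field a totally real multiquadratic extension $K$ of $k$, and as ambient group $\PO_{f,K}$, with $f$ an admissible form over $k$. Mila \cite{Mila} identified $K$ with the field of definition of the gluing isometries. He deduced that for even $n$ and $k=\Q$ or $\Q(\sqrt2)$, pieces of commensurable manifolds give fields $K$ of arbitrarily large degree. Building on work of Fisher, Lafont, Miller and Stover \cite{FLMS}, he also proved that the nonarithmetic Coxeter $5$-simplex is not commensurable to any gluing of arithmetic pieces \cite[Th.~1.3]{Mila}, and left open whether such examples exist in higher dimensions. Kolpakov \cite{Kolpakov} has recently found noncompact ones in dimension $4$, with a trace field that is not totally real.

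In this article we construct closed examples in all dimensions $n\geq4$. They have a much stronger property. By a \emph{geodesic submanifold} of a closed hyperbolic $n$-manifold we mean a closed immersed totally geodesic submanifold of dimension $d$, with $2\leq d\leq n-1$.

\begin{theorem}\label{th:main}
Let $n\geq4$, and let $f$ be an admissible quadratic form of signature $(n,1)$ over a totally real number field $k\neq\Q$. There are infinitely many commensurability classes of closed hyperbolic $n$-manifolds with trace field $k$ and ambient group $\PO_f$ that contain \emph{no geodesic submanifold}.
\end{theorem}

These manifolds are quasi-arithmetic. They are not arithmetic, since arithmetic manifolds with ambient group $\PO_f$ contain geodesic hypersurfaces.

A nonarithmetic manifold has only finitely many maximal geodesic submanifolds \cite{BFMS}, and in dimension $3$ it may have none. For $n\geq4$, it is pointed out in \cite[\S1]{FLMS} that no nonarithmetic manifold without geodesic hypersurfaces was known. To our knowledge, Theorem~\ref{th:main} gives the first such manifolds. It also seems to give the first hyperbolic manifolds of dimension $n\geq4$, arithmetic or not, without any geodesic submanifold (see \cite{BBKS} for the arithmetic ones).

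Our second theorem realizes all the trace fields and ambient groups that are possible for gluings over $k$.

\begin{theorem}\label{th:fields}
Let $n$, $k$ and $f$ be as above, and let $K$ be any totally real multiquadratic extension of $k$. There are infinitely many commensurability classes of closed hyperbolic $n$-manifolds with trace field $K$ and ambient group $\PO_{f,K}$ that contain no geodesic hypersurface. They are assembled from parts of arithmetic manifolds with trace field $k$, which are \emph{pairwise commensurable} if $n$ is even.
\end{theorem}

Containing a geodesic hypersurface is a commensurability invariant. Hence:

\begin{corollary}
The manifolds of Theorems~\ref{th:main} and~\ref{th:fields} are not commensurable to any gluing of manifolds with nonempty totally geodesic boundary, arithmetic or not, nor to any reflection orbifold.
\end{corollary}

We do not treat the cusped case $k=\Q$. For $K\neq k$ our examples contain geodesic submanifolds of codimension $2$, and we do not know whether this can be avoided. Since all our manifolds are made of parts of arithmetic ones, they do not settle Question~0.4 of \cite{GPS}.

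The idea is to glue along convex sets that contain no plane. In dimension $3$, regluing along a non-geodesic surface is known as mutation \cite{Ruberman}, and it can create non-integral traces \cite{CD}. We perform so many regluings that any plane, from any of its points, reaches one that increases a certain $\fp$-adic height. On a geodesic submanifold this height would attain a maximum.

Section~\ref{sec:background} contains the background and defines walls and twists. In Section~\ref{sec:selection} we find disjoint walls that every plane can reach. Theorem~\ref{th:main} is proved in Section~\ref{sec:main}, and Theorem~\ref{th:fields} in Section~\ref{sec:fields}.

\section{Walls, twists and fields of definition}\label{sec:background}

Throughout, $n\geq4$ and $k\subset\R$ is a totally real number field other than $\Q$. The form $f$ over $k$ is \emph{admissible}: it has signature $(n,1)$ and its other conjugates are positive definite. We write $\Hy=\Hy_f$ for the associated hyperboloid model, $G$ for the identity component of $\SO_f(\R)$, and $G_k=G\cap\SO_f(k)$.

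A \emph{$d$-plane} is a complete totally geodesic subspace of $\Hy$ of dimension $d$. Closed $r$-neighbourhoods are denoted by $N_r$. We often use that a plane contained in $N_r(C)$, with $C$ closed and convex, is contained in $C$.

An \emph{arithmetic group} will be a torsion-free subgroup $\Gamma\subset G_k$ commensurable with $\SO_f(\cO_k)$. It is cocompact, and the stabilizer of a $k$-rational hyperplane acts cocompactly on that hyperplane. Moreover $\Gamma$ is virtually special and its quasiconvex subgroups are separable \cite{BHW,HW}. So the following two results apply. The first is due to Minasyan \cite[Th.~1.1]{Minasyan}. The second follows from Wise's Malnormal Special Quotient Theorem \cite{Wise}; see \cite[Th.~1.4]{Shepherd}.
\begin{itemize}
\item[(S1)] If $\gamma\in\Gamma$ and $Q_1,\dots,Q_s\subset\Gamma$ are quasiconvex subgroups, then $\gamma Q_1\cdots Q_s$ is closed in the profinite topology.
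\item[(S2)] Let $Q_1,\dots,Q_s\subset\Gamma$ be a malnormal collection of quasiconvex subgroups. There are finite-index subgroups $\dot Q_i\subset Q_i$ such that, for all finite-index normal subgroups $Q_i'$ of $Q_i$ contained in $\dot Q_i$, some finite-index normal subgroup $\Gamma'\subset\Gamma$ satisfies $\Gamma'\cap Q_i=Q_i'$ for all $i$.
\end{itemize}

\begin{definition}
\begin{enumerate}
\item A \emph{wall} is a closed convex set $C\subset\Hy$ with nonempty interior, together with a partition of $\Hy-C$ into two nonempty open sets $C^+$ and $C^-$, its \emph{sides}. A plane \emph{crosses} a wall (or a hyperplane) if it meets both sides.
\item A \emph{system of walls} for $\Gamma$ is a family $\cC$ of walls, indexed equivariantly by a $\Gamma$-set with finitely many orbits, such that the stabilizer $\Gamma_C$ of each member $C$ acts cocompactly on $C$.
\item A family is \emph{$R$-separated} if distinct members are at distance $>R$.
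\end{enumerate}
\end{definition}

The sides need not be connected. A system is locally finite, and its stabilizers are quasiconvex and preserve the sides. For $C\in\cC$, the elements $\gamma\in\Gamma-\Gamma_C$ with $\dist(C,\gamma C)\leq R$ form finitely many double cosets of $\Gamma_C$. So (S1) gives:
\begin{itemize}
\item[(S3)] For each $R$, some finite-index normal subgroup of $\Gamma$ has all its orbits in $\cC$ $R$-separated.
\end{itemize}
The sides play no role here, so (S3) also holds for finitely many orbits of arbitrary closed convex sets with cocompact stabilizers.

We now extend the twists of \cite{Mila} to walls. Let $\cW$ be a $1$-separated system of walls for an arithmetic group $\Delta$, and let $A=\Delta\bs\Hy$. Let $C,C'\in\cW$ lie in different orbits, and let $\theta\in G_k$ satisfy
\[
\theta C^\pm=C'^{\pm},\qquad \theta\Delta_C\theta^{-1}=\Delta_{C'}.
\]
The images $Y,Y'\subset A$ of $C,C'$ have small disjoint open neighbourhoods $U=U^-\sqcup Y\sqcup U^+$ and $U'=U'^-\sqcup Y'\sqcup U'^+$. The map $\theta$ induces an isometry $U\to U'$ respecting these decompositions.

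\begin{definition}
The \emph{twist} of $A$ along $\theta$ is obtained from $A-(Y\cup Y')$ by attaching two copies of $U$. The first is attached by the inclusion on $U^-$ and by $\theta$ on $U^+$. The second is attached by $\theta$ on $U^-$ and by the inclusion on $U^+$.
\end{definition}

In other words, we cut along the positive boundaries of $Y$ and $Y'$ and reglue crosswise. The result is a closed, possibly disconnected, hyperbolic manifold with transition maps in $G_k$. One can twist along several disjoint pairs of orbits at once.

Finally, the \emph{trace field} of a Zariski-dense subgroup $\Lambda\subset G$ is the field $K'$ generated by its traces in the adjoint representation. The \emph{ambient group} is the form over $K'$ of the adjoint group whose $K'$-points contain $\Lambda$ \cite{Vinberg}. As in \cite{Mila}, our notation does not distinguish $\PO_f$ from its identity component. The next lemma is the argument of \cite[\S3]{Mila}, freed from the assumption on the boundary.

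\begin{lemma}\label{lem:field}
Let $\Lambda\subset G$ be a lattice with trace field $K'$ and ambient group $\mathbf G$, and let $B\subset\Lambda$ be Zariski-dense. Let $f'$ be admissible over $k$, and let $g\colon\Hy_f\to\Hy_{f'}$ be an isometry with $gBg^{-1}\subset\SO_{f'}(k)$. Then $k\subset K'$, and the isomorphism $\mathbf G\to\PO_{f'}$ induced by $g$ is defined over $K'$.
\end{lemma}

\begin{proof}
The adjoint traces of $B$ lie in $k$ and are unbounded, while their images under any nontrivial embedding of $k$ are bounded. So no such embedding fixes the trace field of $B$, which therefore equals $k$. The isomorphism sends a Zariski-dense set of $K'$-points to $K'$-points, so it is defined over $K'$.
\end{proof}

\section{Selecting disjoint walls}\label{sec:selection}

The walls of a system usually intersect. This section shows that one can select far apart walls in such a way that no plane is shielded from any prescribed type of wall.

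\begin{theorem}\label{th:selection}
Let $\cC$ be a system of walls for an arithmetic group $\Gamma$, partitioned into invariant subsets called \emph{types}. Let $\cP$ be a closed $\Gamma$-invariant set of $d$-planes, with $d\geq2$. Assume that each plane of $\cP$ crosses a wall of every type, and is contained in no wall. Then for every $R$ there are a finite-index subgroup $\Delta\subset\Gamma$ and a $\Delta$-invariant $R$-separated family $\cW\subset\cC$ with the following property.
\begin{itemize}
\item[$(*)$] Let $\Pi\in\cP$, let $z\in\Pi$ lie in no wall of $\cW$, and let $\tau$ be a type. There is a path in $\Pi$ from $z$ to a point $z'$ lying in no wall of $\cW$, such that all walls of $\cW$ met by the path have type $\tau$, and $z,z'$ lie on opposite sides of one of them.
\end{itemize}
\end{theorem}

Note that each plane of $\cP$ has a point outside the walls of $\cW$, because it is connected.

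A \emph{pointed plane} is a pair $(\Pi,z)$ with $z\in\Pi\in\cP$. Modulo $\Gamma$, pointed planes form a compact space. We begin by drawing trees in them that do not follow any wall.

\begin{lemma}\label{lem:escape}
For every $r$ there is $\ell(r)$ with the following property. For every pointed plane $(\Pi,z)$, every open ball of radius $\pi/12$ in the sphere of directions of $\Pi$ at $z$ contains the direction of a segment of length $\ell(r)$ that is contained in $N_r(C)$ for no $C\in\cC$.
\end{lemma}

\begin{proof}
Otherwise we find in the limit a pointed plane $(\Pi,z)$ and an open set of directions such that each corresponding ray lies in some $N_r(C)$. Only finitely many walls come near $z$, and each accounts for a closed set of directions. So one $N_r(C)$ contains an open cone of $\Pi$, and hence arbitrarily large balls of $\Pi$. Move their centres into a compact set by $\Gamma_C$ and pass to a limit. This gives a plane of $\cP$ in $N_r(C)$, hence in $C$, a contradiction.
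\end{proof}

Fix a large $\ell\geq\ell(4)$. By the lemma, each pointed plane $(\Pi,z)$ contains an infinite binary tree $T=T(\Pi,z)$ with root $z$ such that the edges are segments of length $\ell$, adjacent edges make angles $\geq\pi/2$, and no edge lies in $N_4(C)$ for any $C\in\cC$.

A segment that subtends an angle $\geq\pi/5$ at a point passes within distance $2$ of that point. By the usual estimates on broken geodesics, we may thus take $\ell$ so large that the following hold.
\begin{itemize}
\item[(G1)] Vertices at combinatorial distance $i$ in $T$ are at distance $\geq i\ell/2$ in $\Hy$.
\item[(G2)] Suppose an arc of $T$ contains a full edge on each side of a vertex $v$. If $x,y$ are within distance $2$ of its two ends, then $[x,y]$ passes within distance $2$ of $v$.
\item[(G3)] Suppose two hyperplanes cross a geodesic at angles $\geq\pi/4$, at points at distance $\geq\ell$. Then they are disjoint, and any segment joining them passes within distance $2$ of both points.
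\end{itemize}

Next we construct finite covers in which the walls stay small while the trees unwrap. This is in the spirit of the weak separation theorem of Agol--Groves--Manning \cite{AGM}. Triple cosets are used for a related purpose in \cite{Shepherd}.

\begin{lemma}\label{lem:covers}
For every $R$ there are a constant $c$ and subgroups $\Delta_t\subset\Gamma$, for $t\geq1$, such that:
\begin{enumerate}
\item $[\Gamma:\Delta_t]\leq e^{ct}$;
\item each $\Delta_t$-orbit in $\cC$ is $R$-separated, and $[\Gamma_C:\Gamma_C\cap\Delta_t]\leq c$ for all $C\in\cC$;
\item if $v,v'$ are vertices of a tree $T(\Pi,z)$ and $\dist(v,v')\leq t$, then
\[
\dist(v,v')\leq c\,\bigl(\dist(\Delta_tv,v')+1\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By compactness there is a finite union $\cH$ of $\Gamma$-orbits of $k$-rational hyperplanes such that every segment of length $1$ crosses a member of $\cH$ at an angle $\geq\pi/4$. Call $H,H'\in\cH$ \emph{linked} if they meet each other, or if both meet a common wall of $\cC$.

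For fixed $H,H'$, the set of $\gamma\in\Gamma$ such that $H$ and $\gamma H'$ are linked is a finite union of sets of the form $\Gamma_H\gamma_1\Gamma_{H'}$ and $\Gamma_H\gamma_1\Gamma_C\gamma_2\Gamma_{H'}$. It is profinitely closed by (S1). There are finitely many orbits of pairs $H,H'$ at distance $\leq5\ell$. Using also (S3), we get a finite-index normal subgroup $\Delta\subset\Gamma$ such that:
\begin{itemize}
\item its orbits in $\cC$ are $R$-separated, and its orbits in $\cH$ are $5\ell$-separated;
\item if $\dist(H,H')\leq5\ell$ and $H,H'$ are not linked, then no member of $\Delta H$ is linked to a member of $\Delta H'$.
\end{itemize}

Let $W$ be the right-angled Coxeter group with one generator for each $\Delta$-orbit in $\cH$, where two generators commute when the orbits have linked members. For points $x,y$ on no member of $\cH$, let $w(x,y)\in W$ be the product of the orbits crossed by a generic path from $x$ to $y$. It does not depend on the path, since intersecting hyperplanes give commuting generators. Its word length satisfies
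\begin{equation}\label{eq:upper}
|w(x,y)|\leq c_1(\dist(x,y)+1)
\end{equation}
for some constant $c_1$. The map $\delta\mapsto w(x,\delta x)$ is a homomorphism $\Delta\to W$, independent of $x$ up to conjugation. The hyperplanes meeting a wall $C$ are pairwise linked. Taking $x\in C$, we see that $\Delta\cap\Gamma_C$ has finite image, of order bounded independently of $C$.

Now let $x,y$ be generic points within distance $1$ of two vertices of a tree $T$. We claim that
\begin{equation}\label{eq:lower}
|w(x,y)|\geq(\dist(x,y)-1)/4\ell .
\end{equation}
Parametrize $[x,y]$ by arc length. For each integer $i\geq0$ with $4\ell i+1\leq\dist(x,y)$, choose $H_i\in\cH$ crossing $[x,y]$ at an angle $\geq\pi/4$, at a point $y_i$ with parameter in $[4\ell i,4\ell i+1]$.

By (G2), all vertices of the relevant arc of $T$ are within distance $2$ of $[x,y]$. Since $\dist(y_i,y_{i+1})\geq3\ell$, two consecutive ones are within distance $2$ of $[y_i,y_{i+1}]$. If a wall $C$ met both $H_i$ and $H_{i+1}$, then (G3) would give $[y_i,y_{i+1}]\subset N_2(C)$, and an edge of $T$ would lie in $N_4(C)$. So $H_i$ and $H_{i+1}$ are not linked, and their generators do not commute.

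A word in $W$ is brought to minimal length by repeatedly deleting two equal letters that commute with all letters between them. Apply this to the word read along $[x,y]$, and consider the first deletion involving some $H_i$. The other deleted letter comes from another hyperplane of $\Delta H_i$, crossed at distance $>5\ell$ from $y_i$. Then $H_{i-1}$ or $H_{i+1}$ is still present between the two, which is impossible. So no $H_i$ is ever deleted, and \eqref{eq:lower} follows.

The Tits representation embeds $W$ in some $\GL_N(\Z)$, with entries growing at most exponentially in the word length. So there is an integer $q_t\leq e^{c_2t}$ such that no nontrivial element of length $\leq c_1(2t+3)$ is trivial modulo $q_t$. Let $\Delta_t$ be the kernel of $\Delta\to W\to\GL_N(\Z/q_t)$. Then (1) and (2) hold.

For (3), let $\delta\in\Delta_t$ minimize $\dist(\delta v,v')$, so that this distance is at most $t$. Take generic points $x,y$ within distance $1$ of $v,v'$. The element $w(x,\delta x)$ is trivial modulo $q_t$ and has length $\leq c_1(2t+3)$, so it is trivial. Hence $w(x,y)=w(\delta x,y)$, and (3) follows from \eqref{eq:upper} and \eqref{eq:lower}.
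\end{proof}

The walls can now be selected at random.

\begin{proof}[Proof of Theorem~\ref{th:selection}]
By compactness there are $\rho$ and $\varepsilon\in(0,1)$ with the following property. For each pointed plane $(\Pi,v)$ and each type $\tau$, there is a wall $C(v)$ of type $\tau$ both of whose sides contain a point of $\Pi$ at distance $\leq\rho$ from $v$ and $>\varepsilon$ from $C(v)$. Put $r=2\ell+3$. We may assume
\[
R>\max\{8\ell+4,\ 2\rho+2,\ \ell(r)+2r\}.
\]
Let $\Delta_t$ be given by Lemma~\ref{lem:covers}, with $t$ large. Below, ``bounded'' means independently of $t$ and of the pointed plane.

Call two distinct $\Delta_t$-orbits in $\cC$ \emph{neighbours} if they have members at distance $\leq R$. Mark each orbit independently with probability $1/2$. Let $\cW$ be the union of the marked orbits having no marked neighbour. This family is $\Delta_t$-invariant and $R$-separated.

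The orbits \emph{relevant} to a point $v$ are those with a member within distance $R$ of $v$, together with their neighbours. Their marks determine the walls of $\cW$ within distance $R$ of $v$. By Lemma~\ref{lem:covers}(2), their number is bounded, and their images in $\Delta_t\bs\Hy$ lie within bounded distance of the image of $v$. By Lemma~\ref{lem:covers}(3) and (G1), there is thus an even integer $L$, independent of $t$, with this property: two vertices of a tree at combinatorial distance $\geq L$, and at distance $\leq t$ in $\Hy$, have no relevant orbit in common.

Put $m=\lfloor t/5\ell\rfloor$. We only use vertices of depth $\leq2m+L+2$. For large $t$ they are at mutual distance $\leq t$.

Fix a tree $T=T(\Pi,z)$ and a type $\tau$. For a vertex $v$ of even depth, let $T_v$ be the union of the edges in the two generations below $v$. Call $v$ \emph{safe} if $T_v$ is at distance $>2$ from all walls of $\cW$.

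At least three of the four grandchildren of a safe vertex $v$ are safe. Indeed, at most one wall of $\cW$ comes within distance $4\ell+2$ of $v$. If it made two grandchildren unsafe, then by convexity and (G2) it would come within distance $2$ of their last common ancestor, which lies in $T_v$.

Call a vertex \emph{reachable} if it is safe and so are all its ancestors of even depth. Call a vertex $v$ of depth $2m+L$ \emph{good} if $C(v)\in\cW$ and the arc from the root to $v$ is at distance $>2$ from all walls of $\cW$ of type other than $\tau$.

\begin{claim}
The probability that the root is safe and no vertex is good is at most $\exp(-3^m/c_3)$, with $c_3$ bounded.
\end{claim}

To see this, condition on the marks of all orbits relevant to vertices of depth $\leq2m$, and suppose that the root is safe. There are at least $3^m$ reachable vertices of depth $2m$. Choose at least $3^m/2^L$ of them at mutual combinatorial distance $\geq L$. For each chosen $u$, let $E_u$ be the event that $u$ has a good descendant. It depends only on the orbits relevant to the $L$ generations below $u$. Their number is at most some bounded $b$, and different $u$ give disjoint sets of orbits. So the events $E_u$ are conditionally independent.

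Each $E_u$ can occur. First leave unmarked all the orbits on which we have not conditioned. Then $u$ has a reachable descendant $v$ of depth $2m+L$. No orbit relevant to $v$ has been conditioned on, so they are all unmarked. Now mark the orbit of $C(v)$. This adds that orbit to $\cW$ and changes nothing else, so $v$ becomes good. Hence $E_u$ has conditional probability $\geq2^{-b}$, which proves the claim.

By Lemma~\ref{lem:covers}(1), there is a set of at most $e^{c_4t}$ pointed planes with the following property. Up to $\Delta_t$, every pointed plane is the image of some $(\Pi,z)$ in the set by an isometry moving each point of the ball $B(z,t+\rho)$ by less than $\varepsilon$. The bound in the claim is doubly exponential in $t$. So for large $t$ we can fix the marks such that, for all $(\Pi,z)$ in this set and all types, there is a good vertex whenever the root is safe.

It remains to check $(*)$ for a pointed plane $(\Pi_0,z_0)$ with $z_0$ outside the walls of $\cW$. We first join $z_0$ in $\Pi_0$, without meeting a wall of $\cW$, to a point $z_1$ at distance $>r$ from all of them. Suppose $z_0$ is within distance $r$ of some $C\in\cW$. By convexity, the rays of $\Pi_0$ in a whole hemisphere of directions at $z_0$ miss $C$. By Lemma~\ref{lem:escape}, one of them leaves $N_r(C)$ within length $\ell(r)$. The other walls stay at distance $>r$ from this segment, by the choice of $R$.

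Now approximate $(\Pi_0,z_1)$ by some $(\Pi,z)$ in our set. Its root is safe, so there is a good vertex $v$. Follow $T$ from $z$ to $v$, and then go straight to the chosen point on the side of $C(v)$ not containing $z_0$. This last segment lies in $N_{2\rho}(C(v))$, so it is at distance $>2$ from the other walls of $\cW$. The approximating isometry carries this path to a path in $\Pi_0$ starting at $z_1$, which completes the path required in $(*)$.
\end{proof}

\section{Main Theorem}\label{sec:main}

This section proves Theorem~\ref{th:main}. Call a wall \emph{arithmetic} if some subgroup of an arithmetic group acts cocompactly on it, preserving its sides. The first task is to find a suitable wall to glue along.

\begin{proposition}\label{prop:wall}
There is an arithmetic wall containing no $2$-plane.
\end{proposition}

We need two lemmas. The first is a special case of a theorem of Lee and Oh \cite{LO}, which has a short proof in our setting.

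\begin{lemma}\label{lem:finite}
Let $C$ be a closed convex set whose stabilizer $Q$ in an arithmetic group acts cocompactly on it. Let $d\geq2$, and assume that $C$ contains no $(d+1)$-plane. Then the $d$-planes in $C$ have cocompact stabilizers and form finitely many $Q$-orbits.
\end{lemma}

\begin{proof}
By (S3) we may assume that $Q\bs C$ embeds in a closed arithmetic manifold. By Ratner and Shah \cite{Ratner,Shah}, the closure of the image of a $d$-plane in a closed hyperbolic manifold is a closed immersed totally geodesic submanifold. For a $d$-plane in $C$ this closure lies in $Q\bs C$, so it has dimension $d$. Thus the plane has cocompact stabilizer.

It remains to show that the closed set of $d$-planes in $C$ is discrete. Suppose that $\Pi_i\to\Pi$ with $\Pi_i\neq\Pi$. The sets $\Pi_i\cap N_1(\Pi)\neq\Pi_i$ contain balls with radii tending to infinity. Enlarge each ball until it contains a point $x_i$ at distance exactly $1$ from $\Pi$. Move the $x_i$ into a compact set by the stabilizer of $\Pi$, and pass to a limit. We get a $d$-plane $\Pi'\neq\Pi$ in $C$ such that $\Pi'\cap N_1(\Pi)$ contains a horoball of $\Pi'$. Both planes have cocompact stabilizers, so their common stabilizer acts cocompactly on $\Pi'\cap N_1(\Pi)$. As this set contains arbitrarily large balls, it is all of $\Pi'$. Hence $\Pi'=\Pi$, a contradiction.
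\end{proof}

The second lemma is a combination result of a familiar kind; compare \cite{BC}.

\begin{lemma}\label{lem:union}
For every $m$ there is $R$ with the following property. Let $\cA$ be a union of at most $m$ families of hyperplanes, each $R$-separated. Then each component $\Omega$ of $\bigcup_{H\in\cA}N_1(H)$ is quasiconvex, and its limit set is not the whole sphere.
\end{lemma}

\begin{proof}
Let $\sigma$ be a shortest path in $\Omega$ between two points. It meets each convex set $N_1(H)$ in a segment. So a subpath of length $<R-2$ consists of at most $m$ segments, each lying in some $N_1(H)$.

We claim that the length of such a subpath exceeds the distance between its ends by at most a constant depending only on $m$. If the excess were very large, approximation by a tree would give two of the segments that stay within a distance depending only on $m$ along very long subsegments. By exponential convergence of geodesics, the middle point $x$ of the first subsegment is then within distance $1/2$ of its hyperplane, and within distance $1/2$ of a point $y$ of the second. So $[x,y]\subset\Omega$, and this shortens $\sigma$. The claim follows.

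For large $R$, the local-to-global principle shows that $\sigma$ is a quasigeodesic with constants depending only on $m$. So $\Omega$ is quasiconvex with such a constant. If its limit set were the whole sphere, we would have $\Hy=\bigcup_{H\in\cA}N_\kappa(H)$ with $\kappa$ depending only on $m$. But for large $R$, a ball of radius $R/3$ meets at most $m$ of these sets, and they have too little volume to cover it.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:wall}]
Let $R$ be given by Lemma~\ref{lem:union} for $m=n^2$. We construct a union $\cA$ of at most $m$ $R$-separated families of $k$-rational hyperplanes, invariant under an arithmetic group $\Delta$, such that every $2$-plane crosses a member of $\cA$. Start with one nonempty family, given by (S3). The $n$-plane $\Hy$ crosses its members. We may assume that $\Delta$ consists of integral matrices congruent to $1$ modulo a prime $\fp$.

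Let $2\leq d\leq n-1$, and assume that every $(d+1)$-plane crosses a member of $\cA$. The closed chambers of $\cA$ are convex, have cocompact stabilizers and form finitely many $\Delta$-orbits. A $d$-plane crossing no member of $\cA$ lies in a closed chamber. By Lemma~\ref{lem:finite}, such planes form finitely many closed $\Delta$-orbits.

Let $S$ run through representatives of these orbits. Choose a nonzero vector $v_S$ in the smallest $k$-subspace of $k^{n+1}$ whose real span contains $S$. Scale it so that it is $\fp$-integral and some coordinate, say the $j(S)$-th, is a $\fp$-unit. By weak approximation there is a $\fp$-integral linear form $\lambda_S$ over $k$, congruent to $x_{j(S)}$ modulo $\fp$, such that $S$ crosses the hyperplane $H_S=\{\lambda_S=0\}$. If $j(S)=j(S')$ and $\delta\in\Delta$, then $\lambda_{S'}(\delta v_S)$ is a $\fp$-unit. Therefore $\delta S\not\subset H_{S'}$.

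For each $j$, let $\cP$ be the union of the orbits of the planes $S$ with $j(S)=j$. Apply Theorem~\ref{th:selection} to $\cP$ and to the translates of the corresponding walls $N_1(H_S)$, all of one type. We get at most $n+1$ new $R$-separated families, which we add to $\cA$, shrinking $\Delta$ accordingly. Now every $d$-plane crosses a member of $\cA$. After the step $d=2$ we have used at most $1+(n+1)(n-2)\leq m$ families.

Let $\Omega$ be a component as in Lemma~\ref{lem:union}. Its stabilizer in $\Delta$ acts cocompactly on it, so it is quasiconvex and of infinite index. In particular there are other components. Following a generic segment from a hyperplane in $\Omega$ to a hyperplane outside $\Omega$, we find a closed chamber $C$ with one facet in $\Omega$ and one in a component $\Omega'\neq\Omega$. By (S1) we can shrink $\Delta$ so that $\Omega'$ is not a $\Delta$-translate of $\Omega$.

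Let $C^+$ be the union of the open half-spaces beyond the facets of $C$ that lie in $\Delta\Omega$. Let $C^-$ be the union of those beyond the other facets. Facets of different kinds span disjoint hyperplanes, so $C^+\cap C^-=\emptyset$. Thus $C$ is a wall. Its stabilizer in $\Delta$ acts cocompactly and preserves the sides. Being a chamber of $\cA$, it contains no $2$-plane.
\end{proof}

Next we choose the gluing isometries. Let $\fp$ be a finite place of $k$, and let $F$ be a finite extension of $k_\fp$. For a matrix $X$ over $F$, let $\|X\|$ be the largest absolute value of its entries.

\begin{lemma}\label{lem:height}
There are $g_1,\dots,g_s\in\SO_f(k_\fp)$ such that, for every nonzero traceless $(n+1)\times(n+1)$ matrix $X$ over $F$, some $j$ satisfies
\[
\|g_jXg_j^{-1}\|>\|X\|\qquad\text{and}\qquad\|g_j^{-1}Xg_j\|>\|X\|.
\]
\end{lemma}

\begin{proof}
As $n+1\geq5$, the form $f$ is isotropic over $k_\fp$. So $\SO_f$ has a nontrivial cocharacter $\chi$ over $k_\fp$. By Schur's lemma, $\SO_f$ acts nontrivially on the span of the conjugates of $X$. Since $\SO_f$ is almost simple, $\chi$ has both positive and negative weights on this span. Hence $h^{-1}Xh$ has nonzero components of positive and of negative weight for all $h$ in a nonempty Zariski-open set. We can take $h\in\SO_f(k_\fp)$. Then $h\chi(a)h^{-1}$ satisfies both inequalities when $|a|$ is large. The inequalities define open sets in the compact projective space of traceless matrices, so finitely many elements suffice.
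\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Here $F=k_\fp$ and $d=2$. We keep the letters because the argument is used again in Section~\ref{sec:fields}.

\emph{Step 1: the walls.} Let $P\subset\SO_f(k_\fp)$ be a compact open subgroup such that $P$, $g_jPg_j^{-1}$ and $g_j^{-1}Pg_j$ consist of integral matrices, for all $j$. Then
\begin{equation}\label{eq:P}
\|\theta X\theta^{-1}\|=\|g_j^{\pm1}Xg_j^{\mp1}\|\qquad\text{for all }\theta\in Pg_j^{\pm1}P.
\end{equation}
Let $\Gamma\subset P$ be an arithmetic group. Let $C$ be the wall of Proposition~\ref{prop:wall}, with its group $Q$.

The types will be the pairs $(j,\pm)$. Put $P_{(j,+)}=P$ and $P_{(j,-)}=Pg_j$. By weak approximation, $G_k\cap P_\tau$ is dense in $G$ for each type $\tau$. Crossing is an open condition. So by compactness there are finitely many $u\in G_k\cap P_\tau$ such that every $d$-plane crosses a $\Gamma$-translate of some $uC$. Replace $Q$ by a finite-index subgroup so that $uQu^{-1}\subset\Gamma$ for all these $u$ and all $\tau$.

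Index the translates of $uC$ by $\Gamma/uQu^{-1}$. We obtain a system in which each wall of type $\tau$ has the form $uC$, with $u\in G_k\cap P_\tau$, and has stabilizer $uQu^{-1}$. Apply Theorem~\ref{th:selection} to the set of all $d$-planes, with $R\geq1$. This gives $\Delta$ and $\cW$.

\emph{Step 2: the twists.} A nontrivial element of $\Delta$ preserving a wall has its axis in that wall. So the stabilizers of representatives of $\Delta\bs\cW$ form a malnormal collection. Let $Q'$ be any sufficiently deep finite-index normal subgroup of $Q$. By (S2), after shrinking $\Delta$, each wall $uC\in\cW$ has stabilizer exactly $uQ'u^{-1}$ in $\Delta$.

Let $A=\Delta\bs\Hy$. Given walls $uC$ and $u'C$ in $\cW$ of types $(j,+)$ and $(j,-)$, we can now twist $A$ along $\theta=u'u^{-1}\in Pg_jP$. For each $j$, pair orbits of type $(j,+)$ with orbits of type $(j,-)$ until one of the two types is exhausted, and perform all these twists. Let $M=\Lambda\bs\Hy$ be a component of the result, with $\Lambda\subset G_k$.

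\emph{Step 3: heights.} Let $M^\circ\subset M$ be the part coming from the complement in $A$ of all walls of $\cW$, and let $E\subset\Hy$ be its preimage. Near a point $x\in E$, the map $E\to M^\circ\subset A$ is induced by an element $h_x\in G_k$. The coset $\Delta h_x$ is well defined, and takes finitely many values on each bounded subset of $E$. Moreover $\Delta h_{\gamma x}=\Delta h_x\gamma^{-1}$ for $\gamma\in\Lambda$. Given a nonzero traceless matrix $X$ over $F$, define the \emph{height}
\[
\eta(x)=\|h_xXh_x^{-1}\|,\qquad x\in E.
\]

\begin{claim}
If a $d$-plane $\Pi$ contains $x\in E$, then it contains $y\in E$ with $\eta(y)>\eta(x)$.
\end{claim}

Choose $j$ as in Lemma~\ref{lem:height} for the matrix $h_xXh_x^{-1}$. Let $\tau=(j,\pm)$ be a type that was exhausted in Step~2. Let $\sigma$ be the path given by $(*)$ for $(h_x\Pi,h_xx)$ and $\tau$. By convexity we may assume that it meets each wall in at most one segment. It leaves some wall by the side opposite to the one by which it entered; consider the first such wall.

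Now follow $h_x^{-1}\sigma$ in $\Pi$. By the definition of a twist, the coset $\Delta h_x$ is unchanged when the path leaves a wall by the side by which it entered. Just after the wall under consideration, we reach a point $y\in E$ with $h_y\in Pg_j^{\pm1}Ph_x$. By \eqref{eq:P} and the choice of $j$ we have $\eta(y)>\eta(x)$. This proves the claim.

Suppose that $M$ has a geodesic submanifold. It lifts to a plane $S\neq\Hy$, of dimension $\geq d$, whose stabilizer $\Lambda_S$ acts cocompactly. The orthogonal projection onto the linear span of $S$ is not scalar and commutes with $\Lambda_S$. Commuting with $\Lambda_S$ is a linear condition defined over $k$. So some nonzero traceless matrix $X$ over $k$ commutes with $\Lambda_S$. The corresponding height is $\Lambda_S$-invariant, and hence takes finitely many values on $S\cap E$.

The components of $\Hy-E$ are isometric copies of $C$, which contain no $2$-plane. So $S\cap E$ is not empty, and $\eta$ attains a maximum on it. This contradicts the claim.

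\emph{Step 4: invariants.} Since $\Lambda\subset G_k$, Lemma~\ref{lem:field} shows that $M$ has trace field $k$ and ambient group $\PO_f$.

If $\Lambda$ were bounded in $\SO_f(F)$, each height would take finitely many values on $E$, contrary to the claim. So $\Lambda$ is unbounded at $\fp$. Being finitely generated, it is unbounded at only finitely many places. This finite set of places is a commensurability invariant: by Zariski-density, a commensuration induces an automorphism of the ambient group defined over the trace field. As $\fp$ was arbitrary, we obtain infinitely many commensurability classes.
\end{proof}

The theorem of Ratner and Shah recalled in the proof of Lemma~\ref{lem:finite} now gives:

\begin{corollary}
In the manifolds of Theorem~\ref{th:main}, the image of every $2$-plane is dense.
\end{corollary}

\section{Prescribing the trace field}\label{sec:fields}

In \cite{Mila} the trace field acquires $\sqrt a$ when the forms $f_0\perp\langle b\rangle$ and $f_0\perp\langle ab\rangle$ are glued along the hyperplane defined by $f_0$. Here we replace that hyperplane by a branched hypersurface. Fix a totally positive $a\in k$.

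\begin{lemma}\label{lem:forms}
There is a decomposition $f\cong f_0\perp\langle b\rangle$, with $b$ totally positive, such that for even $n$ the form $f'=f_0\perp\langle ab\rangle$ is isomorphic to $af$.
\end{lemma}

\begin{proof}
By the Hasse--Minkowski theorem, $f$ represents every totally positive $b$. This settles the case of odd $n$. For even $n$, put $e=(-1)^{n/2}\det f$. By weak approximation there is an element $\nu=x^2-ay^2$, with $x,y\in k$, such that $b=e\nu$ is totally positive. The forms $f_0$ and $af_0$ have the same discriminant and signatures. Their Hasse invariants differ by the Hilbert symbol $(a,(-1)^{n/2}\det f_0)=(a,\nu)=1$. So $f_0\cong af_0$, and $f'\cong af$.
\end{proof}

Write $f_0=q\perp\langle c\rangle$ with $c$ totally positive. We view $\Hy_{f_0}$ as the hyperplane $\{x_n=0\}$ in both $\Hy_f$ and $\Hy_{f'}$.

The \emph{book} $B(\alpha,\beta)$ is the union of four half-hyperplanes, its \emph{pages}, that have a common boundary, its \emph{binding}, and make consecutive angles $\alpha,\beta,\pi-\alpha,\pi-\beta$. (This is Kawasaki's condition for flat paper folding.) If $\alpha,\beta\in(0,\pi/2)$ are distinct, no two pages lie in the same hyperplane.

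Choose distinct $\alpha,\beta,\alpha',\beta'\in(0,\pi/2)$ such that $\alpha,\beta$ are angles of $k$-rational rotations of the plane $\langle c,b\rangle$, and $\alpha',\beta'$ are angles of $k$-rational rotations of $\langle c,ab\rangle$. We will use only the books $B(\alpha,\beta)$, $B(\alpha',\beta')$, $B(\alpha',\beta)$ and $B(\alpha,\beta')$, for finitely many values of $a$.

Consider a locally finite union of closed convex proper subsets of hyperplanes, also called pages. We say that it is \emph{$D$-creased} if, inside each ball of radius $D$, its distinct pages lie in distinct pages of a single book congruent to one in our finite list.

\begin{lemma}\label{lem:creased}
For every $\kappa$ there is $D$ such that the $\kappa$-neighbourhood of a $D$-creased set contains no hyperplane.
\end{lemma}

\begin{proof}
A hyperplane does not lie in the $\kappa$-neighbourhood of one page. So if it lies in that of a $D$-creased set, then by connectedness it has a point $x$ within distance $\kappa$ of two pages. Then $x$ is at a distance bounded independently of $D$ from the binding of the book associated with the ball of radius $D$ around $x$. If this happened for arbitrarily large $D$, a limit would give a hyperplane in the $\kappa$-neighbourhood of a book. Its sphere at infinity would be covered by four closed hemispheres of four distinct spheres of the same dimension. This is impossible, because at most one of these hemispheres has interior in it.
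\end{proof}

We now construct the branched hypersurface. Let $r_1,\dots,r_4\in\SO_f(k)$ be the rotations of $\langle c,b\rangle$ by the angles $0,\alpha,\alpha+\beta,\pi+\beta$, extended by the identity on $q$. Define $r_j'\in\SO_{f'}(k)$ in the same way from $\alpha',\beta'$. Fix arithmetic groups $\Gamma$ and $\Gamma'$ for $f$ and $f'$. Using (S3), choose a finite-index subgroup $\Gamma_0$ of $\Gamma\cap\SO_{f_0}(k)$ such that:
\begin{itemize}
\item $r_j\Gamma_0r_j^{-1}\subset\Gamma$ and $r_j'\Gamma_0r_j'^{-1}\subset\Gamma'$ for all $j$;
\item $\Hy_q$ projects to an embedded two-sided hypersurface $\Sigma$ of $\Gamma_0\bs\Hy_{f_0}$, with a collar as wide as we wish.
\end{itemize}
Cut $\Gamma_0\bs\Hy_{f_0}$ along $\Sigma$, and keep one component if there are two. Let $Z$ consist of four copies of the result, identified along their boundaries. Using $r_j$ on the $j$-th copy, we get a map $Z\to\Gamma\bs\Hy_f$, modelled on $B(\alpha,\beta)$ near each binding. Using the $r_j'$, we get a map $Z\to\Gamma'\bs\Hy_{f'}$, modelled on $B(\alpha',\beta')$.

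Co-orient the $j$-th copy by $(-1)^jr_je_n$, respectively $(-1)^jr_j'e_n$, where $e_n$ is the last basis vector. Around each binding, the four wedges are then alternately on the positive side and on the negative side of both their faces. Two wedges of the same sign are opposite, so \emph{their angles add up to $\pi$}.

Consider the lift $\widetilde Z\to\Hy_f$ to universal covers. It sends shortest paths to broken geodesics whose angles are bounded below, and whose interior segments are longer than the width of the collar. So for wide collars it is a bi-Lipschitz embedding, with a constant depending only on the angles. The closed convex hull $C_Z$ of $\widetilde Z$ therefore lies in $N_\kappa(\widetilde Z)$, with $\kappa$ depending only on the angles. Moreover $\widetilde Z$ is $D$-creased, with $D$ as large as we wish. By Lemma~\ref{lem:creased}, $C_Z$ contains no hyperplane.

As $\widetilde Z$ is a cycle modulo $2$, its complement has a colouring by two signs that changes across each page. Since $\widetilde Z$ is connected, we can take this colouring to agree with the co-orientation. For wide collars, both signs occur outside $N_\kappa(\widetilde Z)$. This makes $C_Z$ an arithmetic wall, with group $\pi_1Z$. The same holds in $\Hy_{f'}$.

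\begin{proof}[Proof of Theorem~\ref{th:fields}]
Write $K=k(\sqrt{a_1},\dots,\sqrt{a_r})$ with all $a_i$ totally positive. For each $i$, the construction above gives a form $f^{(i)}=f'$ and a complex $Z_i$. Put $f^{(0)}=f$. Let $F$ be the completion of $K$ at a finite place above $\fp$, and let $d=n-1$.

For each form $f^{(i)}$, carry out Steps~1 and~2 of the proof of Theorem~\ref{th:main}, with $R$ large and with additional types. For $i\geq1$ we add one type, made of translates of $C_{Z_i}$. For $i=0$ we add one such type for each of $Z_1,\dots,Z_r$. As before, we take enough $k$-rational translates for every hyperplane to cross a wall of each type. Theorem~\ref{th:selection} applies because no wall contains a hyperplane.

When applying (S2), use the same deep normal subgroup of $\pi_1Z_i$ for $f^{(0)}$ and for $f^{(i)}$. Let $Z_i'$ be the corresponding cover of $Z_i$. We obtain arithmetic manifolds $A_0,\dots,A_r$, which are pairwise commensurable for even $n$ by Lemma~\ref{lem:forms}. Both $A_0$ and $A_i$ contain embedded copies of $Z_i'$, far from each other and from the other walls. Twist each $A_i$ as in Step~2.

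Take disjoint copies of these manifolds so that, for each $i$, the numbers of copies of $Z_i'$ coming from $A_0$ and from $A_i$ agree, and pair them. For each pair, cut along both copies. Then glue the positive side of each to the negative side of the other, by the identity of $Z_i'$. Around each binding the angles add up to $\pi+\pi$, so the result is a closed hyperbolic manifold. Up to $k$-rational isometries on both sides, the transition map across a page is
\[
\phi_i=\operatorname{diag}(1,\dots,1,1/\sqrt{a_i})\colon\Hy_f\to\Hy_{f^{(i)}}.
\]
Let $M=\Lambda\bs\Hy_f$ be a component containing a point of $A_0$ outside all walls. All transition maps are defined over $K$, so we may assume that $\Lambda\subset\SO_f(K)$.

We first exclude geodesic hypersurfaces. Define $E\subset\Hy_f$ as in Step~3, removing the walls of all types. Let $\mathbf Z\subset\Hy_f$ be the preimage of the reglued complexes. A large ball around a point of a binding of $\mathbf Z$ is assembled from four sectors, bounded by a book $B(\alpha',\beta)$ or $B(\alpha,\beta')$. A large ball around a point of a page far from the bindings is assembled from two half-balls. So $\mathbf Z$ is $D$-creased, with $D$ as large as we wish, once the collars and $R$ are large.

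The complement of $E$ lies in the disjoint union of $N_\kappa(\mathbf Z)$ and of copies of the walls from Proposition~\ref{prop:wall}. By Lemma~\ref{lem:creased} and connectedness, every hyperplane meets $E$.

Step~3 now applies, with $h_x\colon\Hy_f\to\Hy_{f^{(i)}}$ and $X$ matrices over $K$. Indeed, the path used in the claim meets only walls of one type $(j,\pm)$, so it avoids the reglued complexes. Hence $M$ has no geodesic hypersurface.

It remains to compute the trace field $K'\subset K$ of $M$. Fix $i\geq1$. By $(*)$, applied to the type of $Z_i$, the component $M$ contains a reglued copy of $Z_i'$. Take three consecutive pages at a binding of a lift of it. The stabilizer in $\Lambda$ of each page is Zariski-dense in the group of its hyperplane \cite[1.7.B]{GPS}, and the groups of two distinct hyperplanes generate $G$. So the first two stabilizers generate a Zariski-dense subgroup $B_1$, and the last two generate a Zariski-dense subgroup $B_2$.

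One of the two wedges between these pages comes from $A_0$, and the other from $A_i$. The groups $B_1$ and $B_2$ are $k$-rational in the charts of their respective wedges. By Lemma~\ref{lem:field}, we have $k\subset K'$, and conjugation by $\phi_i$ is defined over $K'$. On the Lie algebra, this conjugation multiplies the last column by $\sqrt{a_i}$, so $\sqrt{a_i}\in K'$. Hence $K'=K$, and the ambient group is $\PO_{f,K}$. Varying $\fp$ gives infinitely many commensurability classes, as in Step~4.
\end{proof}

\end{document}
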